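\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Symplectic uniformization in positive curvature\\ via primitives of at most linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of McDuff, a complete simply connected K\"ahler manifold of non-positive curvature is symplectomorphic to standard $\R^{2n}$. We prove the counterpart for positive curvature, without assuming integrability: every complete non-compact almost K\"ahler manifold of positive sectional curvature is symplectomorphic to standard $\R^{2n}$. This solves the symplectic version of the uniformization problem of Greene and Wu. It follows from a general criterion: a complete exact symplectic manifold is Liouville as soon as it has a $J$-convex exhaustion whose gradient grows at most linearly. The growth rate is sharp. The criterion also applies to almost K\"ahler manifolds without focal points, and to K\"ahler manifolds with non-negative bisectional curvature and maximal volume growth.
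\end{abstract}

\section{Introduction}

The objects of this paper are connected symplectic manifolds $(M,\omega)$ of dimension $2n$, without boundary, together with an almost complex structure $J$ that is tamed by $\omega$. The formula
\[
|v|^{2}:=\omega(v,Jv)
\]
defines a $J$-invariant Riemannian metric $g$, which we always assume to be \textbf{complete}. If $g=\omega(\cdot,J\cdot)$ then $M$ is \textbf{almost K\"ahler}, and if in addition $J$ is integrable then $M$ is \textbf{K\"ahler}. We call $(M,\omega)$ \textbf{standard} if it is symplectomorphic to $(\R^{2n},\sum dx_{i}\wedge dy_{i})$.

Two classical curvature conditions force $M$ to be diffeomorphic to $\R^{2n}$. The first is that $M$ is simply connected with non-positive sectional curvature. The second, due to Gromoll and Meyer \cite{GM}, is that $M$ is non-compact with positive sectional curvature. Since $\R^{2n}$ carries exotic symplectic forms for $n\geq2$ \cite{Gr}, one has to ask in each case whether $M$ is standard. For the first condition the answer is known in the K\"ahler case.

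\begin{thm}[McDuff \cite{McD}]\label{thm:mcduff}
A complete simply connected K\"ahler manifold of non-positive sectional curvature is standard.
\end{thm}

For the second condition, the question is the symplectic version of the uniformization problem of Greene--Wu and Yau \cite{Yau}, which asks for a biholomorphism with $\C^{n}$. As far as we know, the symplectic version has been open even for K\"ahler metrics, apart from symmetric examples such as the rotation invariant ones of \cite{LZ}. It is not a formal consequence of the holomorphic version, because $\C^{n}$ carries complete K\"ahler forms that are not standard. We will deduce it from the following result.

\begin{thmA}
Assume that $\omega$ is exact, and that $M$ carries a $J$-convex exhaustion $\varphi$ whose gradient has at most linear growth. Then there is a function $\chi$, convex and increasing on the range of $\varphi$, such that $\Phi:=\chi\circ\varphi$ has the following properties.
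\begin{enumerate}
\item $(M,\omega)$ is symplectomorphic to $(M,\omega_{\Phi})$.
\item The Liouville vector field $Z$ of $\lambda_{\Phi}$ is complete, and $d\varphi(Z)>0$ wherever $d\varphi\neq0$.
\end{enumerate}
If $\varphi$ has only one critical point and this point is non-degenerate, then $(M,\omega)$ is standard.
\end{thmA}

Here is the meaning of the terms. For a smooth function $\varphi$ we write
\[
\lambda_{\varphi}:=-d\varphi\circ J,\qquad\omega_{\varphi}:=d\lambda_{\varphi}.
\]
The Liouville vector field of $\lambda_{\Phi}$ is defined by $i_{Z}\omega_{\Phi}=\lambda_{\Phi}$. We denote by $r$ the distance from a fixed point of $M$.

\begin{defn*}
A smooth function $\varphi$ is \textbf{$J$-convex} if $\omega_{\varphi}(v,Jv)>0$ for all $v\neq0$, and \textbf{weakly $J$-convex} if $\omega_{\varphi}(v,Jv)\geq0$ for all $v$. It is an \textbf{exhaustion} if it is proper and bounded below. Its gradient has \textbf{at most linear growth} if
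\begin{itemize}
\item[$\boldsymbol{(\varphi1)}$] there exists $C>0$ such that $|d\varphi|\leq C(1+r)$ on $M$.
\end{itemize}
\end{defn*}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Since $|\lambda_{\varphi}|=|d\varphi|$, condition $(\varphi1)$ says that the primitive $\lambda_{\varphi}$ of $\omega_{\varphi}$ has at most linear growth.
\item No bound is imposed on the curvature, on the injectivity radius, on the Nijenhuis tensor or on a primitive of $\omega$. Nor do we ask for a uniform lower bound on $\omega_{\varphi}$. This last point is essential in positive curvature, where the available function is Lipschitz and so cannot be uniformly convex.
\end{enumerate}

Our starting point is the work of Frauenfelder, Merry and Paternain \cite{FMP}. They add a magnetic term to the symplectic form of a cotangent bundle. If this term has a primitive of at most linear growth on the universal cover, they show that Floer homology is unchanged in atoroidal classes and for small periods. The growth condition keeps their solutions from escaping to infinity, and their continuation is carried out in many pieces. We apply the same idea to the magnetic term $\omega_{\Phi}$, with Moser isotopies in place of Floer cylinders. The hypotheses of Theorem A are used as follows.
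\begin{enumerate}
\item By $J$-convexity, adding a term $\omega_{\chi\circ\varphi}$ to $\omega$ preserves taming. The associated Moser flow never increases $\varphi$.
\item By $(\varphi1)$, this flow is complete in both directions when $\chi'$ is bounded. For general $\chi$ we switch the magnetic term on in infinitely many such pieces, working from the inside out. This gives $\omega\cong\omega+\omega_{\Phi}$, however fast $\chi$ grows.
\item Once $\chi$ grows fast enough the roles are reversed. By exactness, $\omega$ is now a magnetic term with a bounded primitive on $(M,\omega_{\Phi})$, and it can be switched off.
\end{enumerate}
The use of $J$-convex functions to produce Liouville manifolds, and of the reparametrization $\chi$ to make them complete, goes back to Eliashberg and Gromov \cite{EG}; see also \cite{CE}.

Linear growth cannot be replaced by any higher power. Fix $\varepsilon>0$ and give $\R^{2}$ the metric $dr^{2}+f(r)^{2}d\vartheta^{2}$, where $f(r)=r$ near $0$ and $f(r)=r^{-1-\varepsilon}$ for large $r$. The radial function $\varphi$ with $f\varphi'=r^{2}/(1+r^{2})$ is a $J$-convex exhaustion. It has a single critical point, which is non-degenerate, and $|d\varphi|=O(r^{1+\varepsilon})$. However the total area is finite, so the surface is not standard. Its product with $\C^{n-1}$ is not standard either, by the non-squeezing theorem \cite{Gr}. This product is complete, K\"ahler and biholomorphic to $\C^{n}$.

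Our main application is the following.

\begin{corB}[Symplectic uniformization]
Every complete non-compact almost K\"ahler manifold of positive sectional curvature is standard. Moreover, for each $p\in M$ there exists $c>0$ such that, for all large $R$, the geodesic ball $B(p,R)$ contains a symplectic ball of capacity $cR$.
\end{corB}

In particular the volume of $B(p,R)$ grows at least like $R^{n}$. For K\"ahler manifolds this volume bound is due to Chen and Zhu \cite{CZ}, who need only positive bisectional curvature. It is attained by Cao's steady solitons \cite{Cao}, so the order $R$ in Corollary B is optimal.

Theorem A also covers curvature of the other sign.

\begin{corC}
Let $M$ be a complete almost K\"ahler manifold.
\begin{enumerate}
\item If $M$ is simply connected and has no focal points, then $M$ is standard.
\item Suppose that $M$ has negative sectional curvature, and contains a closed connected totally geodesic Lagrangian submanifold $L$ for which $\pi_{1}(L)\to\pi_{1}(M)$ is onto. Then $M$ is symplectomorphic to $T^{*}L$.
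\end{enumerate}
\end{corC}

Part (1) contains Theorem \ref{thm:mcduff}. It also contains the extension of that theorem to almost K\"ahler manifolds of non-positive curvature, which is the symplectic Hadamard question of \cite[Chapter 14]{MS}. We recall that this question has recently been treated by Cristofaro-Gardiner. We have not been able to consult that work, and we claim no priority for the case of non-positive curvature. Totally geodesic submanifolds in the K\"ahler setting of Theorem \ref{thm:mcduff} were studied by Ciriza \cite{Ci}.

In the appendix we assume that $J$ is integrable, and weaken the curvature condition to the one in Yau's problem.

\begin{corD}
Every complete K\"ahler manifold with non-negative holomorphic bisectional curvature and maximal volume growth is standard. The same holds for every complete K\"ahler metric of non-negative sectional curvature on $\C^{n}$.
\end{corD}

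We do not decide whether positive bisectional curvature suffices with no assumption on the volume. Nor do we treat general contractible almost K\"ahler manifolds of non-negative sectional curvature.

\section{Constructing the Liouville form $\lambda_{\Phi}$}

\subsection{Preliminaries}

Note that $\lambda_{\varphi}(Jv)=d\varphi(v)$. For any smooth $\chi:\R\to\R$ we have $\lambda_{\chi\circ\varphi}=\chi'(\varphi)\lambda_{\varphi}$, and therefore
\begin{equation}\label{eq:chain}
\omega_{\chi\circ\varphi}(v,Jv)=\chi'(\varphi)\,\omega_{\varphi}(v,Jv)+\chi''(\varphi)\left(d\varphi(v)^{2}+d\varphi(Jv)^{2}\right).
\end{equation}
Thus a convex non-decreasing function of a weakly $J$-convex function is weakly $J$-convex.

The next identity is known (cf.\ \cite{HL}). It is the reason why integrability plays no role in Corollaries B and C, so we include the proof.

\begin{lem}[Convex functions are $J$-convex]\label{lem:hess}
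If $M$ is almost K\"ahler, then for every smooth function $\varphi$,
\[
\omega_{\varphi}(v,Jv)=\Hess\varphi(v,v)+\Hess\varphi(Jv,Jv).
\]
\end{lem}

\begin{proof}
Let $\nabla$ be the Levi-Civita connection. We have
\[
(\nabla_{v}\lambda_{\varphi})(w)=-\Hess\varphi(v,Jw)-d\varphi((\nabla_{v}J)w),
\]
and hence
\[
\omega_{\varphi}(v,Jv)=\Hess\varphi(v,v)+\Hess\varphi(Jv,Jv)+d\varphi\left((\nabla_{Jv}J)v-(\nabla_{v}J)Jv\right).
\]
Set $T(x,y,z):=g((\nabla_{x}J)y,z)=(\nabla_{x}\omega)(y,z)$. This tensor is skew in $y$ and $z$. Since $\nabla_{x}J$ anticommutes with $J$, it also satisfies $T(x,Jy,z)=T(x,y,Jz)$. These two properties give $T(z,v,Jv)=0$. Now $d\omega=0$ yields
\[
0=T(v,Jv,z)+T(Jv,z,v)+T(z,v,Jv)=T(v,Jv,z)-T(Jv,v,z)
\]
for all $z$. Thus $(\nabla_{v}J)Jv=(\nabla_{Jv}J)v$, which proves the lemma.
\end{proof}

\subsection{The magnetic term}

The following lemma is where the growth condition is used.

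\begin{lem}[Primitives of at most linear growth]\label{lem:moser}
Let $h$ be a complete $J$-invariant metric on $M$, let $\Omega$ be a closed 2-form, and let $\theta$ be a 1-form. Set $\Omega_{t}:=\Omega+t\,d\theta$. Assume that
\[
\Omega_{t}(v,Jv)\geq|v|_{h}^{2}\quad\text{for }t\in[0,1],\qquad|\theta|_{h}\leq C(1+r_{h}),
\]
where $r_{h}$ is the $h$-distance from a fixed point. Then there is a diffeomorphism $\Psi$ of $M$ with $\Psi^{*}\Omega_{1}=\Omega$, and with the following properties.
\begin{enumerate}
\item $\Psi$ fixes every point at which $\theta$ vanishes.
\item $\Psi$ moves each point an $h$-distance of at most $\sup|\theta|_{h}$.
\item If $\theta=a\lambda_{\varphi}$ for a function $a\geq0$, then $\varphi\circ\Psi\leq\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\Omega_{t}$ tames $J$, and so is non-degenerate. Define $X_{t}$ by $i_{X_{t}}\Omega_{t}=-\theta$. Then
\begin{equation}\label{eq:moser}
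|X_{t}|_{h}^{2}\leq\Omega_{t}(X_{t},JX_{t})=-\theta(JX_{t})\leq|\theta|_{h}|X_{t}|_{h}.
\end{equation}
Hence $|X_{t}|_{h}\leq|\theta|_{h}\leq C(1+r_{h})$. By Gronwall's inequality, every trajectory stays in a bounded set, both forwards and backwards in time. Since $h$ is complete, $X_{t}$ generates diffeomorphisms $\Psi_{t}$ of $M$ for $t\in[0,1]$. They satisfy
\[
\tfrac{d}{dt}\Psi_{t}^{*}\Omega_{t}=\Psi_{t}^{*}\left(d\,i_{X_{t}}\Omega_{t}+d\theta\right)=0.
\]
Put $\Psi:=\Psi_{1}$. Properties (1) and (2) follow from $|X_{t}|_{h}\leq|\theta|_{h}$. In the situation of (3), equation \eqref{eq:moser} gives $a\,d\varphi(X_{t})=\theta(JX_{t})\leq0$. Where $a=0$ we have $X_{t}=0$. Thus $d\varphi(X_{t})\leq0$ everywhere.
\end{proof}

The central step in the proof of Theorem A is that the magnetic term may be taken arbitrarily large at infinity. We state this now and prove it in Section \ref{sec:invariance}.

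\begin{thm}[Invariance under convex magnetic terms]\label{thm:inv}
Let $\varphi$ be a weakly $J$-convex exhaustion satisfying $(\varphi1)$. Let $\chi:\R\to\R$ be any smooth convex function that vanishes on $(-\infty,0]$. Then $(M,\omega)$ is symplectomorphic to $(M,\omega+\omega_{\chi\circ\varphi})$.
\end{thm}

\subsection{Defining the Liouville form}\label{sec:define}

Let $\varphi$ be as in Theorem A. After adding a constant we may assume $\varphi\geq1$. Choose any primitive $\lambda$ of $\omega$. The sublevel sets of $\varphi$ are compact and $\varphi$ is $J$-convex. Hence there is a continuous increasing function $a:\R\to(0,\infty)$ such that
\[
a(\varphi)\,\omega_{\varphi}(v,Jv)\geq(1+|\lambda|^{2})|v|^{2}\quad\text{for all }v\in TM.
\]
Choose a smooth function $k$ with $k'\geq1$ on $\R$ and $k\geq\log a$ on $[1,\infty)$. Choose a smooth non-decreasing function $\beta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define $\chi$ by $\chi(0)=0$ and $\chi'=\beta e^{k}$. Then $\chi$ is convex, vanishes on $(-\infty,0]$, and satisfies
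\begin{equation}\label{eq:chi}
\chi''\geq\chi'\geq a\quad\text{on }[1,\infty).
\end{equation}
Set $\Phi:=\chi\circ\varphi$, and let $h$ be the $J$-invariant metric given by $|v|_{h}^{2}:=\omega_{\Phi}(v,Jv)$. By \eqref{eq:chain} and \eqref{eq:chi},
\begin{equation}\label{eq:h}
|v|_{h}^{2}\geq(1+|\lambda|^{2})|v|^{2},\qquad|v|_{h}^{2}\geq\chi'(\varphi)\,d\varphi(v)^{2}.
\end{equation}

\begin{lem}[Switching off $\omega$]\label{lem:off}
The manifolds $(M,\omega_{\Phi})$ and $(M,\omega+\omega_{\Phi})$ are symplectomorphic.
\end{lem}

\begin{proof}
The first inequality in \eqref{eq:h} shows that $h$ is complete and that $|\lambda|_{h}\leq1$. Moreover $(\omega_{\Phi}+t\omega)(v,Jv)\geq|v|_{h}^{2}$ for $t\geq0$. Apply Lemma \ref{lem:moser} with $\Omega=\omega_{\Phi}$ and $\theta=\lambda$.
\end{proof}

\begin{lem}[Completeness of the Liouville field]\label{lem:Z}
The Liouville vector field $Z$ of $\lambda_{\Phi}$ vanishes exactly at the critical points of $\varphi$. It satisfies
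\begin{equation}\label{eq:Z}
0\leq d\varphi(Z)=\frac{|Z|_{h}^{2}}{\chi'(\varphi)}\leq1,
\end{equation}
and it is complete.
\end{lem}

\begin{proof}
The first claim holds because $\omega_{\Phi}$ is non-degenerate and $\lambda_{\Phi}=-\chi'(\varphi)\,d\varphi\circ J$. Next,
\[
|Z|_{h}^{2}=\omega_{\Phi}(Z,JZ)=\lambda_{\Phi}(JZ)=\chi'(\varphi)\,d\varphi(Z).
\]
The second inequality in \eqref{eq:h} then gives $d\varphi(Z)^{2}\leq d\varphi(Z)$, which proves \eqref{eq:Z}. Thus $\varphi$ stays bounded along any trajectory of $Z$ on bounded time intervals. Since $\varphi$ is proper, $Z$ is complete.
\end{proof}

Theorem \ref{thm:inv} together with Lemmas \ref{lem:off} and \ref{lem:Z} gives statements (1) and (2) of Theorem A. The final statement is part of Lemma \ref{lem:model} below.

\section{Proofs}

\subsection{The proof of Theorem \ref{thm:inv}}\label{sec:invariance}

The primitive $\lambda_{\chi\circ\varphi}$ may grow arbitrarily fast, so Lemma \ref{lem:moser} does not apply to it. We cut it into pieces to which the lemma does apply.

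Choose smooth functions $\rho_{j}\geq0$, for $j=0,1,2,\dots$, such that $\rho_{j}$ is supported in $[j-1,j+1]$ and $\sum_{j}\rho_{j}=1$ on $[0,\infty)$. Let $\chi_{j}$ be the function that vanishes on $(-\infty,j-1]$ and satisfies $\chi_{j}''=\rho_{j}\chi''$. Each $\chi_{j}$ is convex and non-decreasing, and its derivative is \textbf{bounded}. The sum $\sum_{j}\chi_{j}$ is locally finite and equals $\chi$. Set
\[
M_{j}:=\{\varphi<j\},\qquad\Omega^{-1}:=\omega,\qquad\Omega^{j}:=\Omega^{j-1}+\omega_{\chi_{j}\circ\varphi},\qquad\Omega^{\infty}:=\omega+\omega_{\chi\circ\varphi},
\]
where the superscripts are indices. Then $\Omega^{\infty}=\Omega^{j}$ on $M_{j}$.

By \eqref{eq:chain}, every form $\Omega$ on the segment from $\Omega^{j-1}$ to $\Omega^{j}$ satisfies $\Omega(v,Jv)\geq|v|^{2}$. The difference $\Omega^{j}-\Omega^{j-1}$ has the primitive $\theta_{j}:=\chi_{j}'(\varphi)\lambda_{\varphi}$, and by $(\varphi1)$,
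\[
|\theta_{j}|\leq(\sup\chi_{j}')\,C(1+r).
\]
Thus Lemma \ref{lem:moser}, with $h=g$, provides diffeomorphisms $\Psi^{j}$ of $M$ such that
\begin{equation}\label{eq:steps}
(\Psi^{j})^{*}\Omega^{j}=\Omega^{j-1},\qquad\Psi^{j}|_{M_{j-1}}=\mathrm{id},\qquad\varphi\circ\Psi^{j}\leq\varphi.
\end{equation}
Put $F_{j}:=\Psi^{j}\circ\dots\circ\Psi^{0}$. This is a diffeomorphism of $M$ with $F_{j}^{*}\Omega^{j}=\omega$.

The third property in \eqref{eq:steps} gives $F_{j}(M_{j})\subseteq M_{j}$. The second then gives $F_{i}=F_{j}$ on $M_{j}$ for all $i\geq j$. Hence there is a smooth map $F:M\to M$ that agrees with $F_{j}$ on $M_{j}$ for every $j$. On $M_{j}$ we have
\[
F^{*}\Omega^{\infty}=F_{j}^{*}\Omega^{j}=\omega.
\]
The map $F$ is an injective local diffeomorphism, since this is true of its restriction to each $M_{j}$.

It remains to show that $F$ is onto. Let $y\in M$, choose $j$ with $y\in M_{j}$, and put $x:=F_{j}^{-1}(y)$. Every $\Psi^{i}$ with $i>j$ fixes $y$. Thus $F_{i}(x)=y$ for all $i\geq j$, and so $F(x)=y$. This proves Theorem \ref{thm:inv}. \qed

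\subsection{Recognizing the model}

The following lemma is of a familiar kind (cf.\ \cite{McD,CE}). We keep the notation of Section \ref{sec:define}.

\begin{lem}\label{lem:model}
Let $L$ be the critical set of $\varphi$.
\begin{enumerate}
\item If $L$ is a single non-degenerate critical point, then $(M,\omega_{\Phi})$ is standard.
\item If $L$ is a closed connected $n$-dimensional submanifold along which $\varphi$ has a Morse--Bott minimum, then $(M,\omega_{\Phi})$ is symplectomorphic to $T^{*}L$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) the critical point is the minimum of $\varphi$. In case (2) the form $\lambda_{\Phi}$ vanishes at every point of $L$, so $L$ is Lagrangian for $\omega_{\Phi}$. Let $E$ be $\R^{2n}$ in case (1) and $T^{*}L$ in case (2). Let $\lambda_{0}$ be the usual Liouville form on $E$, with radial Liouville field $Z_{0}$. Let $\rho$ be the Euclidean norm, respectively a fibrewise norm.

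By the theorems of Darboux and Weinstein, we may identify a neighbourhood of $L$ in $(M,\omega_{\Phi})$ with $\{\rho<2\rho_{0}\}\subseteq(E,d\lambda_{0})$, for some $\rho_{0}>0$. If $\rho_{0}$ is small, there exists $c>0$ such that on this set
\[
d\varphi(Z_{0})\geq c\rho^{2},\qquad d\varphi(Z)\geq c\rho^{2}.
\]
The first inequality follows from Taylor's formula. The second follows from \eqref{eq:Z}, because $|Z|_{h}$, $|d\varphi|$ and $\rho$ are comparable near $L$.

The form $\lambda_{\Phi}-\lambda_{0}$ is closed and vanishes at every point of $L$. Hence it equals $df$ for a function $f=O(\rho^{2})$. Fix $\varepsilon>0$. Since $\int_{0}^{\rho_{0}}d\rho/\rho$ diverges, there is a smooth function $\beta=\beta(\rho)$ with values in $[0,1]$ such that
\[
\beta=0\text{ near }\rho=0,\qquad\beta=1\text{ for }\rho\geq\rho_{0},\qquad|\rho\beta'|\leq\varepsilon.
\]
Define a new primitive $\widehat{\lambda}$ of $\omega_{\Phi}$ by
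\[
\widehat{\lambda}:=\lambda_{0}+d(\beta f)=(1-\beta)\lambda_{0}+\beta\lambda_{\Phi}+f\,d\beta
\]
on $\{\rho\leq\rho_{0}\}$, and by $\widehat{\lambda}:=\lambda_{\Phi}$ elsewhere. On $\{\rho\leq\rho_{0}\}$ its Liouville field is
\[
\widehat{Z}=(1-\beta)Z_{0}+\beta Z+O(\varepsilon\rho).
\]
Since $|d\varphi|=O(\rho)$, we obtain $d\varphi(\widehat{Z})\geq(c-C'\varepsilon)\rho^{2}$ there, with $C'$ independent of $\varepsilon$. Take $\varepsilon<c/C'$. Then $d\varphi(\widehat{Z})>0$ on $M\setminus L$. The field $\widehat{Z}$ is complete, because it equals $Z$ outside a compact set. It equals $Z_{0}$ on $U:=\{\rho<\rho_{1}\}$ for some $\rho_{1}>0$. As $\varphi$ is proper, every backward trajectory of $\widehat{Z}$ enters $U$.

Let $\widehat{\psi}_{t}$ and $\psi_{t}^{0}$ denote the flows of $\widehat{Z}$ and $Z_{0}$. Define
\[
G:E\to M,\qquad G(x):=\widehat{\psi}_{t}(\psi_{-t}^{0}(x)),
\]
where $t$ is so large that $\psi_{-t}^{0}(x)\in U$. This does not depend on $t$, since the two backward flows agree on $U$ and preserve it. Both flows scale the symplectic form by $e^{t}$, so $G$ is symplectic. For each $t$, the map $G$ takes $\psi_{t}^{0}(U)$ diffeomorphically onto $\widehat{\psi}_{t}(U)$. These sets increase with $t$, and they exhaust $E$ and $M$ respectively. Thus $G$ is a symplectomorphism.
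\end{proof}

This completes the proof of Theorem A.

\subsection{The proofs of Corollaries B and C}

We use the following result from Riemannian geometry.

\begin{thm}[Greene--Wu {\cite[Theorem 1]{GW}}]\label{thm:GW}
A complete non-compact Riemannian manifold of positive sectional curvature carries a smooth Lipschitz exhaustion whose Hessian is everywhere positive definite.
\end{thm}

\begin{proof}[Proof of Corollary B]
Let $\varphi$ be the function given by Theorem \ref{thm:GW}, scaled so that $|d\varphi|\leq1$. It is $J$-convex by Lemma \ref{lem:hess}, and it satisfies $(\varphi1)$. Any two points of $M$ are joined by a geodesic, along which $\varphi$ is strictly convex. Hence $\varphi$ has exactly one critical point, a non-degenerate minimum. In particular $M$ is contractible and $\omega=d\lambda$ is exact. By Theorem A, $M$ is standard.

For the second statement, choose a closed Darboux ball $D\subseteq B(p,1)$ for the symplectic form $\omega_{\varphi}$. Let $D'$ be the concentric ball of half the radius, and let $c_{0}$ be its capacity. The Moser field of the path $\omega_{\varphi}+ts\,d\lambda$, $t\in[0,1]$, has size $O(s)$ on $D$. So for small $s>0$ its flow embeds $(D',\omega_{\varphi})$ symplectically in $(D,\omega_{\varphi}+s\omega)$. Taking $s=1/\tau$ and rescaling, we see that $(B(p,1),\omega+\tau\omega_{\varphi})$ contains a symplectic ball of capacity $c_{0}\tau$ for all large $\tau$.

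Now apply Lemma \ref{lem:moser} with $h=g$, $\Omega=\omega$ and $\theta=\tau\lambda_{\varphi}$. It gives a symplectomorphism $\Psi$ from $(M,\omega)$ to $(M,\omega+\tau\omega_{\varphi})$ that moves points by at most $\tau$. The preimage of our ball under $\Psi$ lies in $B(p,1+\tau)$. The claim follows with $c=c_{0}/2$.
\end{proof}

\begin{proof}[Proof of Corollary C]
(1). The absence of focal points means that $g(Y',Y)>0$ for $t>0$, whenever $Y$ is a non-zero Jacobi field with $Y(0)=0$. In particular there are no conjugate points, and the exponential map at any point $p$ is a diffeomorphism. Hence $\omega$ is exact and $\varphi:=\operatorname{dist}(p,\cdot)^{2}$ is smooth. The inequality above says that $\Hess\varphi$ is positive definite. Since $|d\varphi|=2\sqrt{\varphi}$, condition $(\varphi1)$ holds. Now apply Lemma \ref{lem:hess} and Theorem A.

(2). The preimage of $L$ in the universal cover is connected, complete and totally geodesic, and hence convex. Thus the normal exponential map of $L$ is a diffeomorphism onto $M$. Since $\omega|_{L}=0$, the form $\omega$ is exact. The function $\varphi:=\operatorname{dist}(L,\cdot)^{2}$ is a smooth exhaustion satisfying $(\varphi1)$. Its critical set is $L$, which is a Morse--Bott minimum.

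Let $\gamma$ be a unit speed geodesic leaving $L$ orthogonally. Let $Y$ be a non-zero Jacobi field perpendicular to $\gamma$, with $Y(0)$ tangent to $L$ and $Y'(0)$ normal to $L$. Since the curvature is negative,
\[
g(Y',Y)(t)=\int_{0}^{t}\left(|Y'|^{2}-g(R(Y,\gamma')\gamma',Y)\right)ds>0\quad\text{for }t>0.
\]
Hence $\Hess\varphi$ is positive definite on $M\setminus L$. Along $L$, the number $\Hess\varphi(v,v)$ is twice the squared length of the normal component of $v$. Since $J$ exchanges the tangent and normal spaces of $L$, Lemma \ref{lem:hess} gives $\omega_{\varphi}(v,Jv)=2|v|^{2}$ there. Thus $\varphi$ is $J$-convex on all of $M$. The result follows from Theorem A and Lemma \ref{lem:model}.2.
\end{proof}

\appendix

\section{The K\"ahler framework}

In this appendix $J$ is integrable, so that weakly $J$-convex means plurisubharmonic. Integrability gives us the following uniqueness theorem, which frees us from controlling the critical points of $\varphi$.

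\begin{thm}[Eliashberg--Gromov \cite{EG}; see also {\cite[Chapter 11]{CE}}]\label{thm:EG}
Let $\Phi_{0}$ and $\Phi_{1}$ be $J$-convex exhaustions of a complex manifold $M$ whose Liouville vector fields are complete. Then $(M,\omega_{\Phi_{0}})$ and $(M,\omega_{\Phi_{1}})$ are symplectomorphic.
\end{thm}

We also need to pass from weak to strict convexity without losing control of the gradient.

\begin{lem}\label{lem:strict}
Suppose that $M$ carries a weakly $J$-convex exhaustion $u$ with bounded gradient, and a $J$-convex function $\psi\geq1$. Then $M$ carries a $J$-convex exhaustion with bounded gradient.
\end{lem}

\begin{proof}
Let $m:\R^{2}\to\R$ be a regularized maximum. This is a smooth convex function, non-decreasing in each variable, with $m(a,b)\geq\max(a,b)$ and with equality when $|a-b|\geq1$. It takes pairs of plurisubharmonic functions to plurisubharmonic functions.

For $j\geq1$ put $K_{j}:=\{u\leq j\}$, and choose $A_{j}>0$ with $A_{j}\geq\psi+2$ on $K_{j+2}$. Define
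\[
\varphi_{j}:=\begin{cases}
m\left(\psi,A_{j}(u-j-1)\right)&\text{on }K_{j+2},\\
A_{j}(u-j-1)&\text{on }M\setminus K_{j+2}.
\end{cases}
\]
The two expressions agree near $\{u=j+2\}$. Thus $\varphi_{j}$ is smooth, non-negative and weakly $J$-convex, and its gradient is bounded. It equals $\psi$ on $K_{j}$. Set
\[
\varepsilon_{j}:=\frac{2^{-j}}{1+\sup|d\varphi_{j}|},\qquad\varphi:=u+\sum_{j\geq1}\varepsilon_{j}\varphi_{j}.
\]
On $K_{j}$, the terms of index at least $j$ add up to a positive multiple of $\psi$. Hence $\varphi$ is smooth and $J$-convex. It is an exhaustion because $\varphi\geq u$, and $|d\varphi|\leq\sup|du|+1$.
\end{proof}

The \textbf{Busemann function} of a complete non-compact manifold $M$ at a point $p$ is
\[
b(x):=\sup_{\gamma}\lim_{t\to\infty}\left(t-\operatorname{dist}(x,\gamma(t))\right),
\]
where $\gamma$ runs over the rays starting at $p$. It is $1$-Lipschitz. \textbf{Maximal volume growth} means that $\operatorname{vol}B(p,R)\geq cR^{2n}$ for some $c>0$ and all $R$. For a complete non-compact K\"ahler manifold with non-negative bisectional curvature, we use the following published results.
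\begin{enumerate}
\item The function $b$ is plurisubharmonic (Wu \cite{Wu}).
\item The function $b$ is an exhaustion if the sectional curvature is non-negative (Cheeger--Gromoll \cite{CG}), or if the volume growth is maximal (Shen \cite{Sh}).
\item If the initial value of the heat equation is Lipschitz and plurisubharmonic, then the solution is smooth and plurisubharmonic for small positive times (Ni--Tam \cite[Theorem 3.1]{NT}).
\item If the volume growth is maximal, then $M$ is biholomorphic to $\C^{n}$ (Liu \cite{Liu}).
\end{enumerate}

\begin{proof}[Proof of Corollary D]
In both cases the bisectional curvature is non-negative, and $M$ is biholomorphic to $\C^{n}$, by (4) or by assumption. In particular $\omega$ is exact. By (1) and (2), the function $b$ is a plurisubharmonic exhaustion. Let $u:=e^{t\Delta}b$ for a small $t>0$. By (3), $u$ is smooth and weakly $J$-convex. Since the Ricci curvature is non-negative, the usual heat kernel estimates give $|du|\leq1$ and $|u-b|\leq\sqrt{4nt}$. So $u$ is an exhaustion.

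Apply Lemma \ref{lem:strict} with $\psi=1+|z|^{2}$, where $z$ denotes the coordinates on $\C^{n}$. We obtain a $J$-convex exhaustion satisfying $(\varphi1)$. By Theorem A, $(M,\omega)$ is symplectomorphic to $(M,\omega_{\Phi})$, where $\Phi$ is a $J$-convex exhaustion with complete Liouville field. By Theorem \ref{thm:EG} we may replace $\Phi$ by $|z|^{2}/4$, and this function gives the standard form.
\end{proof}

\end{document}
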